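# Darboux coordinates, Levi embeddings and cluster structures for K-theoretic Coulomb branches with arbitrary gauge group and matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato embedded the equivariant K-theory of the affine Grassmannian of G into that of any Levi subgroup, and in particular into a quantum torus. We extend this to the quantized K-theoretic Coulomb branch of any connected reductive group with any representation, over $\mathbb Z[q^{\pm1}]$. We also determine the image in the quantum torus by explicit divisibility conditions. Without matter, the Levi embedding is the localization at a single element. With arbitrary matter, the Coulomb branch is a central specialization of a quantum upper cluster $\mathcal X$-algebra.

## 1. Introduction

Let $G$ be a connected complex reductive group with maximal torus $T$, Weyl group $W$, roots $\Phi$ and simple roots $\alpha_1,\dots,\alpha_r$. Let $F$ be a flavor torus, possibly trivial, and let $N$ be a finite-dimensional representation of $G\times F$. We write $\mathcal A(G,N)$ for the quantized K-theoretic Coulomb branch of [BFN], with integer coefficients. It is a subalgebra of
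$$\mathcal A(G,0)=K^{G\times F\times\mathbb G_m}(\mathrm{Gr}_G),$$
the quantized ring of functions on the BFM space [BFM].

Put $X=X^*(T\times F)$ and $Y=X_*(T)$. Then $\mathbb T=\mathcal A(T,0)$ is the quantum torus with $\mathbb Z[q^{\pm1}]$-basis $x^\nu u^\lambda$ ($\nu\in X$, $\lambda\in Y$) and relations $u^\lambda x^\nu=q^{\langle\lambda,\nu\rangle}x^\nu u^\lambda$.

### Previous results

* **Levi embeddings.** Finkelberg and Tsymbaliuk [FT] constructed maps $\mathcal A(G,0)\to\mathcal A(L,0)$ for Levi subgroups of $G=GL_n$ and conjectured them in general. The homological version is in [FKPRW]. Kato [Ka] constructed embeddings $\mathcal A(G,0)\hookrightarrow\mathcal A(L,0)\hookrightarrow\mathbb T$ over $\mathbb C[q^{\pm1}]$, for $G$ a product of a simply connected group and a torus, with a variant for $\mathrm{Gr}_{G/Z}$. His statement mentions reductive subgroups containing $T$, but the proof, like the conjecture, concerns Levi subgroups. He also gave generators for a localization of $\mathcal A(G,0)$.
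* **Cluster structures.** Gaiotto conjectured that K-theoretic Coulomb branches have cluster structures. Cautis and Williams [CW] proved this for $(GL_n,0)$. Schrader and Shapiro [SS, Theorem 5.13] proved it for quiver gauge theories without loops, where $G$ is a product of general linear groups. See [DKSS] for $GL_n$ with adjoint matter, [Li] for categorifications for some star-shaped quivers, and [Du] for exchange relations when $G$ is simply laced and $N=0$.
* **General $(G,N)$.** Klyuev [Kl] described the algebra by residue conditions on difference operators with rational coefficients.

### New results

For a monomial $v\in\mathbb T$, grade $\mathbb T$ by the rule $bv=q^{\deg_v b}\,vb$. Put $(v;q)_n=\prod_{k=0}^{n-1}(1-q^kv)$ and
$$\mathbb T\langle v;m\rangle=\{b\in\mathbb T:\ \text{for all } n>0,\text{ the part of } b \text{ of degree } -n \text{ lies in } \mathbb T\cdot(v;q)_n^{\,m}\}.$$
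This is the subalgebra $\mathbb T\cap\mathrm{mut}_v^m(\mathbb T)$, where $\mathrm{mut}_v(b)=(v;q)_\infty^{-1}\,b\,(v;q)_\infty$ is quantum mutation. We abbreviate $\mathbb T\langle v\rangle=\mathbb T\langle v;1\rangle$.

Set
$$y_i=u^{-\alpha_i^\vee},\qquad z_i=u^{\alpha_i^\vee}x^{\alpha_i}.$$
The degrees of $x^\nu u^\lambda$ with respect to $y_i$, $z_i$ and $x^\mu$ are, respectively,
$$\langle\alpha_i^\vee,\nu\rangle,\qquad \langle\lambda,\alpha_i\rangle-\langle\alpha_i^\vee,\nu\rangle,\qquad\langle\lambda,\mu\rangle .$$

Consider the following hypothesis.

**(H)** Some central cocharacter $\zeta$ of $G\times F$ acts on $N$ with weight one.

It is vacuous for $N=0$, and it can always be arranged by adding a scaling factor $\mathbb G_m$ to $F$.

**Theorem A (exact Darboux coordinates).** There is an injective $\mathbb Z[q^{\pm1}]$-algebra homomorphism $\Theta_G:\mathcal A(G,0)\to\mathbb T$ such that, for every $N$ satisfying (H),
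$$\Theta_G\big(\mathcal A(G,N)\big)=\bigcap_{i=1}^r\big(\mathbb T\langle y_i\rangle\cap\mathbb T\langle z_i\rangle\big)\ \cap\bigcap_{\mu\in X\text{ antidominant}}\mathbb T\langle x^\mu;\dim N_\mu\rangle .$$

For a standard Levi subgroup $L$, let $U^-$ be the unipotent radical of the opposite standard parabolic, and put $N_L=N^{U^-}$.

**Theorem B (Levi embeddings).** Let $G,F,N$ be arbitrary; (H) is not assumed.

1. The formula $\Delta_{G,L}=\Theta_L^{-1}\Theta_G$ defines injective algebra homomorphisms, transitive in $L$:
$$\mathcal A(G,N)\hookrightarrow\mathcal A(L,N_L)\hookrightarrow\mathcal A(T,N_T)\subset\mathbb T .$$
2. For $N=0$, the map $\Delta_{G,L}$ is the Ore localization at the powers of one element. At $q=1$ it identifies the BFM space of $L$ with a principal open subscheme of that of $G$.

A *seed* is a list of monomials $v_1,\dots,v_n$ with linearly independent exponents. Put $\mathbb L(v_1,\dots,v_n)=\bigcap_k\mathbb T\langle v_k\rangle$. Up to a rescaling of monomials explained in §7.2, this is the quantum universally Laurent algebra (upper cluster $\mathcal X$-algebra) of the seed.

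**Theorem C (cluster structure).** Let $G,F,N$ be arbitrary. Let $\mu_1,\dots,\mu_k$ be the antidominant weights of $N$ that are nontrivial on $T$, listed with multiplicity. Adjoin central invertible variables $t_1,\dots,t_k$ to $\mathbb T$. Then
$$\mathcal A(G,N)\cong\mathbb L(y_i,\,z_i,\,t_jx^{\mu_j})\big/(t_1-1,\dots,t_k-1).$$
If (H) holds and the $\mu_j$ are linearly independent modulo the span of the roots, then $\mathcal A(G,N)\cong\mathbb L(y_i,z_i,x^{\mu_j})$.

The last case applies whenever each irreducible summand of $N$ has its own flavor parameter and a single $W$-orbit of nonzero $T$-weights. This includes all pure gauge theories, all quiver gauge theories with loops allowed, and adjoint matter in types ADE.

We do not claim that these algebras are generated by cluster variables, and we prove no categorification.

**Sources of ideas.** The map $\Theta_G$ is a formal $q$-Whittaker transform, in the spirit of [Ch, DK2, SS]. The filtration in Proposition 3.4 and the elements $P_i$ of Lemma 3.5 come from [Ka], although we do not use the theorems of that paper. Describing matter by divisibility of difference operators follows [Te, SS, Kl]. Lemma 7.1 uses Webster's paths [We]. The shape of the seed is suggested by BPS quivers [ACC].

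## 2. Difference operators

For $N=0$ the flavor torus only tensors everything with $\mathbb Z[X^*(F)]$. We therefore take $F$ trivial in §§2–4.

### 2.1. Notation

Let $R=\mathbb Z[q^{\pm1}][X]$ and write $x^{\nu+k\delta}=q^kx^\nu$. An *affine root* is an element $a=\alpha+k\delta$ with $\alpha\in\Phi$ and $k\in\mathbb Z$. It is positive if $k>0$, or if $k=0$ and $\alpha>0$. Let $R_{\rm loc}$ be obtained from $R$ by inverting all $1-x^a$, and let
$$\mathcal D=\bigoplus_{\kappa\in Y}R_{\rm loc}\,u^\kappa\supset\mathbb T,\qquad d_\kappa=\prod_{\alpha\in\Phi}\ \prod_{0\le k<\langle\kappa,\alpha\rangle}(1-q^{-k}x^{-\alpha}).$$

We order $X$ and $Y$ by dominance, with positive cones $Q_+$ and $Q_+^\vee$. The dominant conjugate of $\kappa$ is $\kappa^+$, and its stabilizer in $W$ is $W_{\kappa^+}$.

A *leading term* of $b=\sum b_\kappa u^\kappa$ is a nonzero term whose $u$-exponent is maximal among those of $b$. We write $b=cu^\lambda+\cdots$ when all other $u$-exponents are $<\lambda$.

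**Lemma 2.1.** Let $V\subset V'$ be additive subgroups of $\mathcal D$. Suppose that for each leading term $cu^\lambda$ of each element of $V'$, the coweight $\lambda$ is dominant and $V$ contains an element $cu^\lambda+\cdots$. Then $V=V'$.

*Proof.* Let $b\in V'$ be nonzero. Only finitely many dominant coweights lie below some exponent of $b$. Cancelling a leading term by an element of $V$ strictly shrinks this set. ∎

### 2.2. The affine Grassmannian

Let $\widetilde W=Y\rtimes W$, with translations written $u^\lambda$. The ring $R_{\rm loc}\rtimes\widetilde W$ acts on $\mathcal D$. Here $\mathcal D$ acts by left multiplication, and $w(fu^\kappa)=w(f)u^{w\kappa}$ for $w\in W$. For a simple affine root $a$ put
$$D_a=\frac1{1-x^a}+\frac1{1-x^{-a}}\,s_a,\qquad\text{so that}\qquad D_af=s_a(f)D_a+\frac{f-s_a(f)}{1-x^a}.\tag{1}$$
For a reduced expression $w=s_{a_1}\cdots s_{a_l}\pi$ with $\ell(\pi)=0$, put $D_w=D_{a_1}\cdots D_{a_l}\pi$. Write $D_i=D_{\alpha_i}$. An element of $\mathcal D$ is fixed by $D_i$ exactly when it is fixed by $s_i$.

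We use the standard Kostant–Kumar description [KK, LSS].

**(K1)** A product $D_vD_w$ equals some $D_{w'}$, with $w'=vw$ if the lengths add. The Schubert class $O_\kappa=D_w(1)$ is independent of $w\in u^\kappa W$. We have $D_iO_\kappa=O_\kappa$ if $\langle\kappa,\alpha_i\rangle\ge0$, and $D_iO_\kappa=O_{s_i\kappa}$ otherwise. Also $D_{w_0}=\sum_{w\in W}w\circ\prod_{\alpha>0}(1-x^\alpha)^{-1}$.

**(K2)** Let $\preceq$ be the Bruhat order on $Y=\widetilde W/W$. Then $O_\kappa\in c_\kappa u^\kappa+\sum_{\kappa'\prec\kappa}R_{\rm loc}u^{\kappa'}$, where $c_\kappa^{-1}=\prod(1-x^{-a})$ over the positive affine roots $a=\alpha+k\delta$ with $k<\langle\kappa,\alpha\rangle$. If $\kappa'\preceq\kappa$, then $\kappa'^+\le\kappa^+$. For dominant $\lambda$, the largest element of $W\lambda$ is $\lambda$ and the smallest is $w_0\lambda$.

**(K3)** Localization identifies $K^{T\times\mathbb G_m}(\mathrm{Gr}_G)$ with $\mathcal K=\bigoplus_\kappa RO_\kappa$. It identifies $\mathcal A:=\mathcal A(G,0)$ with the subalgebra $D_{w_0}\mathcal K=\mathcal K^W$ of $\mathcal D$.

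**Lemma 2.2.**

(a) Each leading term of $b\in\mathcal A$ has the form $fd_\lambda^{-1}u^\lambda$, where $\lambda$ is dominant, $f$ is the coefficient of $O_\lambda$ in $b$, and $f\in R^{W_\lambda}$.

(b) For $\lambda$ dominant and $f\in R^{W_\lambda}$, we have $D_{w_0}\big(w_0(f)O_{w_0\lambda}\big)=fd_\lambda^{-1}u^\lambda+\cdots$.

*Proof.* (a) The set of exponents of $b$ is $W$-stable, so a maximal exponent $\lambda$ is dominant. Suppose some $O_\kappa$ with $\kappa\succ\lambda$ occurs in $b$, and take such a $\kappa$ maximal for $\prec$. Then $\kappa$ and $\kappa^+\ge\lambda$ are exponents of $b$. Hence $\kappa^+=\lambda$, contradicting (K2).

Thus $b_\lambda=fc_\lambda=f/d_\lambda$. Both $b_\lambda$ and $d_\lambda$ are $W_\lambda$-invariant, so $f$ is too.

(b) Every exponent $\kappa\ne w_0\lambda$ of $O_{w_0\lambda}$ has $\kappa^+<\lambda$. Summing the formula for $D_{w_0}$ over the stabilizer of $w_0\lambda$ shows that the coefficient of $u^{w_0\lambda}$ is
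$$w_0(f)\,c_{w_0\lambda}\prod_{\alpha>0,\ \langle w_0\lambda,\alpha\rangle\ne0}(1-x^\alpha)^{-1}=w_0(f/d_\lambda).$$
Now use $W$-invariance. ∎

For dominant $\lambda$ put $M_\lambda=O_\lambda$, which lies in $\mathcal A$ by (K1). For $b\in\mathcal A$ we have $O_\kappa b=D_{u^\kappa}(b)$. Hence $O_\kappa M_\lambda$ is a Schubert class. Lengths of dominant translations add, so $M_\lambda M_{\lambda'}=M_{\lambda+\lambda'}$.

**Enlarging the lattices.** The formulas above define $\mathcal A=\mathcal K^W$, and (K1), (K2) and Lemma 2.2 hold, for any lattices $X\supset\Phi$ and $Y\supset\Phi^\vee$ in rational duality whose pairing is integral on $Y\times\Phi$ and $\Phi^\vee\times X$. One adjoins a root of $q$, which we suppress from the notation. Sections 3 and 4 work in this generality, so they also cover $K^{G\times\mathbb G_m}(\mathrm{Gr}_{G/Z})$ for finite central $Z$.

Call $(X,Y)$ *full* if it contains all fundamental weights $\varpi_i$ and all fundamental coweights $\omega_i$. Any pair can be enlarged to a full one, and $\mathcal A$ is then contained in the enlarged algebra.

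## 3. The transform

Let $\mathbb K=\mathbb Q(q)$ and $\mathbb T_{\mathbb K}=\mathbb K\otimes\mathbb T$. Let $\widehat{\mathbb T}$ be the ring of series $\sum c_{\nu,\kappa}x^\nu u^\kappa$ over $\mathbb K$ supported on finitely many translates of $(-Q_+)\times(-Q_+^\vee)$. Expanding denominators in the variables $x^{-\alpha_i}$ embeds $\mathcal D$ in $\widehat{\mathbb T}$. The *constant term* of a series is its part with $\nu=0$.

**Lemma 3.1.** The $x$-exponents of $O_\kappa$ lie in $-Q_+$. If $\langle\kappa,\alpha\rangle\ge-1$ for all $\alpha>0$, then the constant term of $O_\kappa$ is $u^\kappa$.

*Proof.* For $v\in\widetilde W$ we have
$$vD_a=(1-x^{va})^{-1}v+(1-x^{-va})^{-1}vs_a .$$
Both coefficients are power series in the $x^{-\alpha_i}$. One has constant term $1$ and the other has constant term $0$. By induction, the coefficients of $D_w$ are power series, and its constant term is a single element of $\widetilde W$. So the constant term of $O_\kappa$ is a single $u^{\kappa'}$.

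Under the hypothesis, every root $\alpha+k\delta$ appearing in $c_\kappa$ has $\alpha>0$. Then $c_\kappa$ has constant term $1$, which forces $\kappa'=\kappa$. ∎

**Proposition 3.2.** There is a unique series
$$S=1+\sum_{\beta\in Q_+\setminus0}x^{-\beta}S_\beta,\qquad S_\beta\in\mathbb K[y_1,\dots,y_r],$$
such that $S^{-1}M_\lambda S=u^\lambda$ for all dominant $\lambda$.

*Proof.* Let $\eta=2\rho^\vee$. By Lemma 3.1, $M_\eta=\big(1+\sum_{\gamma>0}x^{-\gamma}m_\gamma\big)u^\eta$ with each $m_\gamma$ a polynomial in the $y_i$. With $S_0=1$, the equation $M_\eta S=Su^\eta$ reads
$$(1-q^{-\langle\eta,\beta\rangle})\,x^{-\beta}S_\beta=\sum_{0<\gamma\le\beta}q^{-\langle\eta,\beta-\gamma\rangle}\,x^{-\gamma}m_\gamma\,x^{\gamma-\beta}S_{\beta-\gamma}.$$
This recursion has a unique solution.

For any dominant $\lambda$, the series $S^{-1}M_\lambda S$ commutes with $u^\eta$ and has $x$-exponents in $-Q_+$. It therefore equals its constant term, which is $u^\lambda$. ∎

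Define the injective homomorphism
$$\Theta=\Theta_G:\mathcal A\to\widehat{\mathbb T},\qquad\Theta(b)=S^{-1}bS .$$
The series $S$ depends only on the root system, so $\Theta$ is compatible with enlarging the lattices.

**Lemma 3.3.** The leading terms of $\Theta(b)$ are the terms $fu^\lambda$ for which $fd_\lambda^{-1}u^\lambda$ is a leading term of $b$.

*Proof.* Write $S=\Gamma+\cdots$, where $\Gamma$ is an invertible series in $x$ alone. Then $S^{-1}cu^\kappa S=c\,\Gamma^{-1}u^\kappa\Gamma+\cdots$ for $c\in R_{\rm loc}$. Applying this to $M_\lambda$ gives $\Gamma^{-1}u^\lambda\Gamma=d_\lambda u^\lambda$ for dominant $\lambda$. The claim follows. ∎

Let $\Sigma\subset X$ be a finite saturated set: it contains the $\alpha$-string from $\nu$ to $s_\alpha\nu$ for every $\nu\in\Sigma$ and $\alpha\in\Phi$. Let $\mathcal K_\Sigma$ be the $\mathbb Z[q^{\pm1}]$-span of the $x^\nu O_\kappa$ with $\nu\in\Sigma$ and $\kappa\in Y$. Every element of $\mathcal A$ lies in some $\mathcal K_\Sigma$.

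**Proposition 3.4 (finiteness).** If $b\in\mathcal A\cap\mathcal K_\Sigma$, then all $x$-exponents of $\Theta(b)$ lie in $\Sigma$. Consequently $\Theta(\mathcal A)\subset\mathbb T_{\mathbb K}$.

*Proof.* By (1), $\mathcal K_\Sigma$ is stable under all $D_w$. It is also stable under right multiplication by $M_\lambda$. So $\mathcal A\cap\mathcal K_\Sigma$ is stable under the commuting operators
$$E_{\lambda,\nu}:\ b\mapsto M_\lambda b-q^{\langle\lambda,\nu\rangle}bM_\lambda\qquad(\lambda\text{ dominant}).$$
Write $\Theta(b)=\sum_\xi x^\xi g_\xi$. The form of $S$ shows that each $g_\xi$ is a Laurent polynomial in $u$. For $b'=\prod_{\nu\in\Sigma}E_{\lambda,\nu}(b)$ we obtain
$$\Theta(b')=\sum_\xi\ \prod_{\nu\in\Sigma}\big(q^{\langle\lambda,\xi\rangle}-q^{\langle\lambda,\nu\rangle}\big)\,x^\xi g_\xi\,u^{|\Sigma|\lambda}.$$
This series has no $x$-exponent in $\Sigma$. On the other hand, by Lemmas 2.2(a) and 3.3, every leading term of $\Theta(b')$ has all its $x$-exponents in $\Sigma$. Hence $b'=0$.

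So if $g_\xi\ne0$, then $\prod_{\nu\in\Sigma}\langle\lambda,\xi-\nu\rangle=0$ for all dominant $\lambda$. Dominant coweights are Zariski dense in $Y_{\mathbb Q}$, so $\xi\in\Sigma$. ∎

**Lemma 3.5.** Suppose $(X,Y)$ is full. Then $P_i=x^{-\varpi_i}(O_{\rho^\vee}-O_{s_i\rho^\vee})$ lies in $\mathcal A$, and
$$\Theta(P_i)=x^{-\varpi_i}(1-y_i)\,u^{\rho^\vee}.$$

*Proof.* For $j\ne i$, the reflection $s_j$ fixes $x^{-\varpi_i}$, and it fixes both Schubert classes by (K1). For $s_i$, write
$$P_i=x^{-\varpi_i}(D_i-1)O_{s_i\rho^\vee}=\frac{x^{-\varpi_i}}{1-x^{-\alpha_i}}\cdot(s_i-1)O_{s_i\rho^\vee}.$$
Both factors on the right change sign under $s_i$. Thus $P_i\in\mathcal A$.

By Lemma 3.1, $P_i$ equals $x^{-\varpi_i}(u^{\rho^\vee}-u^{\rho^\vee-\alpha_i^\vee})$ plus terms with $x$-exponent $<-\varpi_i$. The same is then true of $\Theta(P_i)$. Apply Proposition 3.4 to the set of weights of the irreducible representation with lowest weight $-\varpi_i$. It shows that the additional terms in $\Theta(P_i)$ vanish. ∎

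**Proposition 3.6 (integrality).** $\Theta(\mathcal A)\subset\mathbb T$.

*Proof.* By Proposition 3.4 we may enlarge the lattices and assume they are full. Let $\mathcal C$ be the set of elements of $\Theta(\mathcal A)\cap\mathbb T$ of the form $x^\nu u^\lambda+\cdots$. Their exponents $(\nu,\lambda)$ form a monoid $\Xi$. It contains

* $(0,\lambda)$ for dominant $\lambda$;
* $(-\varpi_i,\rho^\vee)$, by Lemma 3.5;
* $(\nu,0)$ for $W$-invariant $\nu$, because $x^\nu$ then commutes with $S$.

So $\Xi$ generates the group $X\oplus Y$. Hence any finite subset of $X\oplus Y$ can be translated into $\Xi$ by an element of $\Xi$.

Give $x^\nu u^\kappa$ the height $\langle\kappa,2\rho\rangle\in\mathbb Z$. For $b\in\Theta(\mathcal A)\setminus\mathbb T$, define its *gap* as its greatest height minus the greatest height at which it has a non-integral coefficient. Leading terms are integral by Lemma 3.3, so the gap is positive. Suppose such a $b$ exists, and choose one with least gap.

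Right multiplication by an element of $\mathcal C$ shifts both heights by the same amount. We may therefore assume that all monomials of $b$ of greatest height have exponents in $\Xi$. Cancel them by an integral combination of elements of $\mathcal C$. This does not change $b$ modulo $\mathbb T$, so it decreases the gap, a contradiction. ∎

## 4. The image for N = 0

Until Theorem 4.4, assume that $(X,Y)$ is full. Fix $i$ and write $\alpha,\varpi,\omega,s,y,z$ for $\alpha_i,\varpi_i,\omega_i,s_i,y_i,z_i$. In this section monomials may have any nonzero coefficient in $\mathbb K$.

The *bidegree* of a monomial is $(p,p')=(\deg_y,\deg_z)$. For $x^\nu u^\lambda$ we have $p+p'=\langle\lambda,\alpha\rangle$. The bidegrees of $y$ and $z$ are $(0,-2)$ and $(2,0)$. A monomial is *neutral* if its bidegree is $(0,0)$.

"Graded" and "homogeneous" will refer to the grading of $\mathbb T_{\mathbb K}$ by exponents modulo $\mathbb Q\alpha\oplus\mathbb Q\alpha^\vee$. The graded pieces are the joint eigenspaces for conjugation by neutral monomials. Within a graded piece, the bidegree determines the exponent.

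The *top term* of a nonzero homogeneous element is its term $fu^\lambda$, $f\in\mathbb K[X]$, with $\langle\lambda,\alpha\rangle$ largest. Call $fu^\lambda$ *admissible* if $\langle\lambda,\alpha\rangle>0$, or if $\langle\lambda,\alpha\rangle=0$ and $s(f)=f$.

Let $\mathcal V$ be the graded $\mathbb K$-algebra generated by the neutral monomials and
$$A=u^\omega,\qquad B=x^\varpi u^\omega,\qquad C=x^\varpi+x^{\varpi-\alpha}(1-y).$$

**Lemma 4.1.** Let $\mathcal V'\supset\mathcal V$ be a graded subspace of $\mathbb T_{\mathbb K}$ in which all top terms are admissible. Then $\mathcal V'=\mathcal V$.

*Proof.* Let $fu^\lambda$ be homogeneous and admissible. Write $\lambda=n\omega+\lambda_0$ with $u^{\lambda_0}$ neutral. Write $f=f_0+f_1x^\varpi$ with $f_0,f_1$ invariant under $s$, where $f_1=0$ if $n=0$.

Each $f_j$ is a polynomial in $x^\varpi+x^{\varpi-\alpha}$ over the neutral monomials in $x$. Substituting $C$ for $x^\varpi+x^{\varpi-\alpha}$ gives elements $F_j\in\mathcal V$. A homogeneous component of $(F_0A^n+F_1BA^{n-1})u^{\lambda_0}$ then has top term $fu^\lambda$.

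So any top term in $\mathcal V'$ can be cancelled by an element of $\mathcal V$. Conclude by induction on $n\ge0$. ∎

**Lemma 4.2.** All top terms in $\mathcal U=\mathbb T_{\mathbb K}\langle y\rangle\cap\mathbb T_{\mathbb K}\langle z\rangle$ are admissible, and $\mathcal U=\mathcal V$.

*Proof.* The algebra $\mathcal U$ is graded and contains $A$, $B$ and the neutral monomials. The monomials of $C$ have bidegrees $(1,-1)$, $(-1,1)$ and $(-1,-1)$. The part of $C$ with $p=-1$ is $x^{\varpi-\alpha}(1-y)$, and the part with $p'=-1$ is $-x^{\varpi-\alpha}y(1-z)$. So $\mathcal V\subset\mathcal U$.

Let $b\in\mathcal U$ be nonzero and homogeneous. Over its monomials put
$$-n=\min p,\qquad -n'=\min p',\qquad d=\max(p+p').$$
Then $b$ has a monomial of bidegree $(-n,p')$ with $p'\ge2n-n'$. For $n\le0$ this is trivial. For $n>0$, the part with $p=-n$ is a nonzero multiple of $(y;q)_n$, so it contains two monomials whose values of $p'$ differ by at least $2n$.

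It follows that $d\ge n-n'$. Symmetrically $d\ge n'-n$, so $d\ge0$.

Suppose $d=0$. Then $n=n'$, and the argument shows that the bidegrees $(-n,n)$ and $(n,-n)$ both occur. In particular $n\ge0$. Cancel the monomial of bidegree $(n,-n)$ by subtracting $cC^n$ with $c$ neutral. The result is either zero or again has $d=0$, with smaller $n$. By induction, $b$ is a sum of elements $cC^k$ with $c$ neutral, so its top term is admissible.

Lemma 4.1 now gives $\mathcal U=\mathcal V$. ∎

**Lemma 4.3.** $\Theta(\mathcal A)\subset\mathcal U$.

*Proof.* Let $\mathcal B=\mathbb K\,\Theta(\mathcal A)$. We use the following observation.

$(*)$ Suppose a $\mathbb K$-subalgebra contains a monomial $\sigma$ and an element $b=b_0+\dots+b_n$, where $\sigma b_k=c_kb_k\sigma$ with distinct scalars $c_k$. Then it contains each $b_k\sigma^n$.

To see this, apply the operators $b\mapsto\sigma b-c_lb\sigma$ for all $l\ne k$.

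*Step 1: neutral monomials in $\mathcal B$.* Let $\chi_j\in R^W\subset\mathcal A$ be the irreducible character of highest weight $\varpi_j$. Then $\Theta(\chi_j)=\chi_j+\cdots$. Its $x$-exponents are weights of $\chi_j$ by Proposition 3.4, and its coefficient of $x^{\varpi_j}$ is exactly $1$.

All other weights of $\chi_j$ are $\le\varpi_j-\alpha_j$. Applying $(*)$ with $\sigma=u^{\omega_j}$ gives $x^{\varpi_j}u^{n\omega_j}\in\mathcal B$ for some $n$.

For $j\ne i$, this monomial and $u^{\omega_j}$ are neutral. The algebra $\mathcal B$ also contains all monomials with $W$-invariant exponents. Hence the monoid $\mathsf S$ of neutral monomials in $\mathcal B$ generates the group of all neutral monomials.

*Step 2: localization.* Put
$$\mathcal B'=\{b\in\mathbb T_{\mathbb K}:\ b\sigma\in\mathcal B\text{ for some }\sigma\in\mathsf S\}.$$
Repeated use of $(*)$ shows that $\mathcal B'$ is a graded subspace. Homogeneous elements commute with $\mathsf S$ up to scalars, so $\mathcal B'$ is an algebra. It contains all neutral monomials.

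The top term of a homogeneous element of $\mathcal B$ is a leading term, so it is admissible by Lemmas 2.2 and 3.3. Multiplication by a neutral monomial preserves admissibility. Thus all top terms in $\mathcal B'$ are admissible.

*Step 3: $A,B,C\in\mathcal B'$.* We know that $A\in\mathcal B$. The homogeneous component of $\Theta(\chi_i)$ containing $x^\varpi$ is
$$C'=x^\varpi+x^{\varpi-\alpha}g(y),\qquad g\in1+y\,\mathbb K[y].$$
Applying $(*)$ to $C'$ and $A$ shows that $B$ and $x^{\varpi-\alpha}g(y)u^\omega$ lie in $\mathcal B'$.

The monomials $x^{2\varpi-\alpha}$ and $u^{\omega-\rho^\vee}$ are neutral, so Lemma 3.5 gives $x^{\varpi-\alpha}(1-y)u^\omega\in\mathcal B'$. Hence
$$x^{\varpi-\alpha}\big(g(y)-1+y\big)u^\omega\in\mathcal B'.$$
Every $u$-exponent of this element pairs negatively with $\alpha$. By admissibility it is zero, so $C'=C$.

Lemmas 4.1 and 4.2 now give $\mathcal B'=\mathcal V=\mathcal U$. ∎

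**Theorem 4.4.** For any pair of lattices, $\Theta(\mathcal A)$ equals $\mathcal U_G:=\bigcap_i\big(\mathbb T\langle y_i\rangle\cap\mathbb T\langle z_i\rangle\big)$.

*Proof.* The inverse of $(v;q)_n$ is a power series in $v$ over $\mathbb Z[q^{\pm1}]$. So divisibility of an element of $\mathbb T$ by $(v;q)_n$ can be tested after enlarging scalars and lattices. Proposition 3.6 and Lemma 4.3 then give $\Theta(\mathcal A)\subset\mathcal U_G$.

Conversely, let $fu^\lambda$ be a leading term of $b\in\mathcal U_G$, and fix $i$. The part of $b$ with $u$-exponents in $\lambda+\mathbb Z\alpha_i^\vee$ still lies in $\mathbb T\langle y_i\rangle\cap\mathbb T\langle z_i\rangle$. Each homogeneous component of $fu^\lambda$ is the top term of a homogeneous component of this part. Lemma 4.2, applied in full lattices, gives $\langle\lambda,\alpha_i\rangle\ge0$, with $s_i(f)=f$ in case of equality.

Thus $\lambda$ is dominant and $f\in R^{W_\lambda}$. By Lemmas 2.2(b) and 3.3, $\Theta(\mathcal A)$ contains an element $fu^\lambda+\cdots$. Lemma 2.1 finishes the proof. ∎

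## 5. Matter: proof of Theorem A

Restore the flavor torus. Let $\mathsf N$ be a finite $W$-stable multiset in $X$, with multiplicities $m_\mu$. Put
$$e_{\kappa,\mu}=\prod_{\langle\kappa,\mu\rangle\le k<0}(1-q^kx^\mu),\qquad e_\kappa=\prod_\mu e_{\kappa,\mu}^{\,m_\mu},$$
$$\mathcal A(\mathsf N)=\{b\in\mathcal A:\ b_\kappa\in e_\kappa R_{\rm loc}\text{ for all }\kappa\}.$$
Note that $w(e_{\kappa,\mu})=e_{w\kappa,w\mu}$ for $w\in W$.

A *triangular family* for $\mathsf N$ consists of one element $fe_\lambda d_\lambda^{-1}u^\lambda+\cdots$ for each dominant $\lambda$ and each $f$ in a $\mathbb Z$-basis of $R^{W_\lambda}$.

When $\mathsf N$ is the multiset of weights of $N$, we use two standard facts. They are the localization theorem and the filtration by Schubert varieties of [BFN, §§4–6], in the K-theoretic form of [BFN, Remark 3.9]; see also [FT, §8] and [SS, §2].

**(M1)** Pullback to the zero section embeds $\mathcal A(G,N)$ in $\mathcal A$ as a subalgebra contained in $\mathcal A(\mathsf N)$. The embedding is compatible with restriction of the flavor torus.

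**(M2)** $\mathcal A(G,N)$ has a $\mathbb Z$-basis that is a triangular family.

Here $e_\kappa$ is, up to a unit, the Euler class of $t^\kappa N[[t]]/(t^\kappa N[[t]]\cap N[[t]])$. Loop rotation acts only on the loop coordinate $t$.

By (M2) and Lemma 2.1, every triangular family in $\mathcal A(G,N)$ is a basis. In particular, if we add a scaling factor to $F$ and then set its parameter to $1$, the resulting map onto $\mathcal A(G,N)$ is surjective.

We say that $\mathsf N$ satisfies (H) if some $W$-invariant homomorphism $\zeta:X\to\mathbb Z$ equals $1$ on $\mathsf N$. The elements $1-q^kx^\mu$ with $\mu\in\mathsf N$ and $k\in\mathbb Z$ are then pairwise non-associate primes of $R$. None of them divides a nonzero element of $\zeta$-degree zero, so they remain pairwise non-associate primes in $R_{\rm loc}$.

**Lemma 5.1.** Under (H), every triangular family in $\mathcal A(\mathsf N)$ is a basis. In particular $\mathcal A(G,N)=\mathcal A(\mathsf N)$ when $\mathsf N$ comes from $N$.

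*Proof.* Let $fd_\lambda^{-1}u^\lambda$ be a leading term of an element of $\mathcal A(\mathsf N)$. Then $e_\lambda$ divides $f$ in $R_{\rm loc}$, hence in $R$, and the quotient is $W_\lambda$-invariant. Apply Lemma 2.1, and then (M1) and (M2). ∎

**Proposition 5.2.** If $\mathsf N$ satisfies (H), then
$$\Theta(\mathcal A(\mathsf N))=\mathcal U_G\cap\bigcap_{\mu\text{ antidominant}}\mathbb T\langle x^\mu;m_\mu\rangle .$$

*Proof.* Let $\widehat R\subset\widehat{\mathbb T}$ be the subring of series in $x$ alone. For $\mu\in\mathsf N$, let $\widehat{\mathbb T}^\mu$ be the set of series whose $u^\kappa$-coefficient lies in $e_{\kappa,\mu}^{m_\mu}\widehat R$ for every $\kappa$. We make three observations.

*(i) $\widehat{\mathbb T}^\mu$ is a subring.* Each $u$-coefficient of a product is a finite sum. Moreover $e_{\kappa+\kappa',\mu}$ divides $e_{\kappa,\mu}\cdot u^\kappa e_{\kappa',\mu}u^{-\kappa}$. This follows from $[l+l',0)\subset[l,0)\cup[l+l',l)$, with $l=\langle\kappa,\mu\rangle$ and $l'=\langle\kappa',\mu\rangle$.

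*(ii) If $\mu$ is antidominant, then $S^{\pm1}\in\widehat{\mathbb T}^\mu$.* The $u$-exponents $\kappa$ of $S^{\pm1}$ lie in $-Q_+^\vee$. So $\langle\kappa,\mu\rangle\ge0$ and $e_{\kappa,\mu}=1$.

*(iii) For an element of $R$ or $R_{\rm loc}$, divisibility by $e=e_{\kappa,\mu}^{m_\mu}$ in that ring is equivalent to divisibility in $\widehat R$.* Since $\zeta$ vanishes on roots, the rings $R\subset R_{\rm loc}\subset\widehat R$ are graded by $\zeta$, and each element has finitely many components. Also $e$ is $1$ plus terms of positive degree. If $c=ec'$, the components of $c'$ are therefore determined recursively as $R$-linear combinations of those of $c$.

Now let $b\in\mathcal A$. By (iii) and coprimality, $b\in\mathcal A(\mathsf N)$ if and only if $b\in\widehat{\mathbb T}^\mu$ for all $\mu\in\mathsf N$. The group $W$ fixes $b$ and permutes these divisibility conditions in $R_{\rm loc}$. So it suffices to impose them for antidominant $\mu$.

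For such $\mu$, (i) and (ii) show that $b\in\widehat{\mathbb T}^\mu$ if and only if $\Theta(b)\in\widehat{\mathbb T}^\mu$. Finally, if $\langle\kappa,\mu\rangle=-n<0$, then $e_{\kappa,\mu}u^\kappa=u^\kappa(x^\mu;q)_n$. With (iii), this gives $\mathbb T\cap\widehat{\mathbb T}^\mu=\mathbb T\langle x^\mu;m_\mu\rangle$. Theorem 4.4 completes the proof. ∎

Lemma 5.1 and Proposition 5.2 prove **Theorem A**.

## 6. Proof of Theorem B

Let $J$ index the simple roots of $L$. The monomials $y_j,z_j$ with $j\in J$ are the same for $G$ and $L$, so $\mathcal U_G\subset\mathcal U_L$.

(1) A lowest weight vector for $L$ in $N^{U^-}$ is a lowest weight vector for $G$. So each weight of $N_L$ has the form $\mu=\nu+\sum_{j\in J}n_j\alpha_j$, with $\nu$ antidominant for $G$ and $n_j\ge0$. For $i\notin J$ this gives $\langle\alpha_i^\vee,\mu\rangle\le0$.

Hence every $L$-antidominant weight of $N_L$ is $G$-antidominant, and its multiplicity in $N_L$ is at most its multiplicity in $N$. Under (H), Theorem A gives
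$$\Theta_G(\mathcal A(G,N))\subset\Theta_L(\mathcal A(L,N_L)).\tag{2}$$

In general, add a scaling factor to $F$, so that (2) holds, and then set its parameter to $1$. This specialization commutes with $\Theta_G$ and $\Theta_L$. It is surjective on Coulomb branches, as noted after (M2). So (2) holds without (H).

Transitivity follows from the formula for $\Delta_{G,L}$ and from $(N_L)_{L'}=N_{L'}$ for $L'\subset L$. Finally, $\Theta_T$ is the identity.

(2) Choose $\sigma=x^\nu u^\lambda$ with
$$\langle\alpha_j^\vee,\nu\rangle=\langle\lambda,\alpha_j\rangle=0\quad(j\in J),\qquad0<\langle\alpha_i^\vee,\nu\rangle<\langle\lambda,\alpha_i\rangle\quad(i\notin J).$$
Then $\sigma$ has degree zero for $y_j,z_j$ when $j\in J$, and positive degree for $y_i,z_i$ when $i\notin J$. Thus $\sigma\in\mathcal U_G$ and $\sigma^{-1}\in\mathcal U_L$.

For $b\in\mathcal U_L$ and large $n$, neither $b\sigma^n$ nor $\sigma^nb$ has a part of negative degree for any $y_i,z_i$ with $i\notin J$. So both lie in $\mathcal U_G$. Hence $\mathcal U_L$ is the Ore localization $\mathcal U_G[\sigma^{-1}]$. Reducing modulo the central element $q-1$ gives the open immersion. ∎

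## 7. Cluster structures

### 7.1. Proof of Theorem C

We need triangular families also for multisets that do not come from a representation.

**Lemma 7.1.** For every finite $W$-stable multiset $\mathsf N$, the set $\mathcal A(\mathsf N)$ contains a triangular family.

*Proof.* Let $\widetilde W$ act on $Y_{\mathbb R}$ with $u^\lambda p=p-\lambda$. View $\phi=\mu+k\delta$ as the function $\phi(p)=\langle p,\mu\rangle+k$. Define
$$e(p,p')=\prod(1-x^\phi),$$
where the product runs over $\phi=\mu+k\delta$ with $\mu\in\mathsf N$, $k\in\mathbb Z$ and $\phi(p)<0\le\phi(p')$. Directly from the definition:

* $e(0,-\kappa)=e_\kappa$, and $w\,e(p,p')=e(wp,wp')$ for $w\in\widetilde W$;
* $e(p,p'')$ divides $e(p,p')e(p',p'')$, with equality if $p'$ lies on the segment $[p,p'']$.

Fix $\kappa\in Y$, and let $w$ be the shortest element of $u^\kappa W$. The segment from a generic point $\epsilon$ of the fundamental alcove to $-\kappa$ determines a minimal gallery, and hence a reduced expression $w=s_{a_1}\cdots s_{a_l}\pi$. Put $w_j=s_{a_1}\cdots s_{a_j}$.

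Let $\epsilon\to0$ along a sequence for which this expression is constant and the wall-crossing points converge. Their limits $p_1,\dots,p_l$ lie in this order on the segment from $0$ to $-\kappa$. The point $\bar p_j=w_j^{-1}p_j$ is fixed by $s_{a_j}$. Put $\bar p_0=0$, $\bar p_{l+1}=\pi(0)$ and $f_j=e(\bar p_j,\bar p_{j+1})$, and define
$$h_\kappa=f_0D_{a_1}f_1\cdots D_{a_l}f_l\,\pi(1)\in\mathcal K .$$
The segment property gives $\prod_jw_j(f_j)=e_\kappa$. So by (1),
$$h_\kappa\in e_\kappa O_\kappa+\sum_{\kappa'\prec\kappa}RO_{\kappa'} .$$

Next, expand each $D_{a_j}$ into its two terms. A subword with partial products $v_0=1,v_1,\dots,v_l$ contributes an $R_{\rm loc}$-multiple of
$$\prod_je(v_j\bar p_j,\,v_j\bar p_{j+1})\cdot u^{\kappa'},\qquad\text{where }-\kappa'=v_l\pi(0).$$
Since $v_{j-1}\bar p_j=v_j\bar p_j$, this product is divisible by $e(0,-\kappa')=e_{\kappa'}$. Thus $h_\kappa\in\bigoplus_{\kappa'}R_{\rm loc}\,e_{\kappa'}u^{\kappa'}$, a subspace stable under $R_{\rm loc}\rtimes W$.

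For dominant $\lambda$ and $f\in R^{W_\lambda}$, it follows that $D_{w_0}(w_0(f)h_{w_0\lambda})\in\mathcal A(\mathsf N)$. By Lemma 2.2(b) and (K2), this element is $fe_\lambda d_\lambda^{-1}u^\lambda+\cdots$. ∎

*Proof of Theorem C.* Weights trivial on $T$ have $e_{\kappa,\mu}=1$ and impose no condition. The last assertion is therefore a case of Theorem A.

For the first assertion, enlarge $X$ by flavor weights $\tau_1,\dots,\tau_k$, with $t_j=x^{\tau_j}$. Put $\widetilde{\mathsf N}=\bigsqcup_j(W\mu_j+\tau_j)$. It satisfies (H), with $\zeta$ the total degree in the $t_j$. By Proposition 5.2,
$$\mathcal A(\widetilde{\mathsf N})\cong\mathbb L(y_i,z_i,t_jx^{\mu_j}).$$

Set all $t_j$ equal to a single variable $t$. By Lemma 5.1, this maps $\mathcal A(\widetilde{\mathsf N})$ into the Coulomb branch of $N$ with an added scaling parameter $t$. Setting $t=1$ then maps it into $\mathcal A(G,N)$.

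Let $R$ denote the coefficient ring before adjoining the $t_j$. For each dominant $\lambda$ and each $f$ in a $\mathbb Z$-basis of $R^{W_\lambda}$, Lemma 7.1 provides an element $f\tilde e_\lambda d_\lambda^{-1}u^\lambda+\cdots$ of $\mathcal A(\widetilde{\mathsf N})$, where $\tilde e_\lambda$ is formed from $\widetilde{\mathsf N}$. By Lemma 5.1, these elements form a basis over $\mathbb Z[t_1^{\pm1},\dots,t_k^{\pm1}]$.

Their images form a triangular family in $\mathcal A(G,N)$, hence a $\mathbb Z$-basis. So the map is surjective, and its kernel is generated by the $t_j-1$. ∎

### 7.2. Comparison with the usual definition

We use [BZ, Theorem 5.1]: for a quantum seed with frozen variables inverted, the intersection of its torus with the tori of the adjacent seeds equals the intersection of the tori of all mutation-equivalent seeds. This intersection is the quantum upper cluster algebra.

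Let $v_1,\dots,v_n$ be a seed in our sense, with exponents $\gamma_1,\dots,\gamma_n\in\Lambda=X\oplus Y$. The lattice $\Lambda$ has the skew form
$$\{(\nu,\lambda),(\nu',\lambda')\}=\langle\lambda,\nu'\rangle-\langle\lambda',\nu\rangle .$$
By linear independence, it extends to a rational skew form on $\Lambda'=\Lambda\oplus\bigoplus_k\mathbb Z\varepsilon_k$ with $\{\varepsilon_k,\gamma_l\}=\delta_{kl}$.

Let $\mathbb T'$ be the corresponding torus, with a basis satisfying $Z^\gamma Z^{\gamma'}=q^{\{\gamma,\gamma'\}/2}Z^{\gamma+\gamma'}$. After adjoining roots of $q$ and of $-1$, we can rescale this basis by a character of $\Lambda'$ so that $v_k=-q^{1/2}Z^{\gamma_k}$.

Take the $Z^{\varepsilon_k}$ as mutable variables. Take a basis of the orthogonal complement of the $\gamma_l$ in $\Lambda'$ as exponents of frozen variables. Take the coordinates of the vectors $-\gamma_l$ as the columns of the exchange matrix. This is a compatible pair in the sense of [BZ].

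Its $k$-th mutated variable is $Z^c+Z^{c+\gamma_k}=Z^c(1-v_k)$ for some $c$ with $\{c,\gamma_k\}=-1$. So the $k$-th adjacent torus is $\mathrm{mut}_{v_k}(\mathbb T')$, and the upper cluster algebra is $\bigcap_k\mathbb T'\langle v_k\rangle$.

All exchange relations are homogeneous for the grading by $\Lambda'/\Lambda$. The degree-zero parts of the cluster tori are the $\mathcal X$-charts. Their intersection is therefore $\mathbb L(v_1,\dots,v_n)$, with scalars extended as above.

**Corollary 7.2.** Let $G$ be simple and simply connected, with Cartan matrix $\mathsf c=(\langle\alpha_i^\vee,\alpha_j\rangle)$. After adjoining roots of $q$ and $-1$, the algebra $K^{G\times\mathbb G_m}(\mathrm{Gr}_{G_{\rm ad}})$ is the quantum upper cluster algebra, without frozen variables, with exchange matrix
$$\begin{pmatrix}\mathsf c-\mathsf c^{T}&\mathsf c^{T}\\-\mathsf c&0\end{pmatrix}.$$

*Proof.* Apply Theorem 4.4 to the weight and coweight lattices. The exponents of $u^{\omega_i}$ and $x^{\varpi_i}u^{\omega_i}$ form a basis of $\Lambda$ dual to those of $z_i$ and $y_i$. They can serve as the $\varepsilon_k$ above, with no enlargement of $\Lambda$. The exchange matrix $(\{\gamma_k,\gamma_l\})$, in the order $z_1,\dots,z_r,y_1,\dots,y_r$, is the one displayed. ∎

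Up to conventions, this is the Q-system matrix of [DK1]. The corollary establishes, in every type and at the level of upper cluster algebras, the cluster structure expected in [CW].
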